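\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{deff}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{exa}{Example}
\newtheorem{rema}{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large Random Lagrangian Planes on Graphs}
\centerline{and}
\centerline{\Large Absolutely Continuous Spectrum}
\vspace{0.4cm}

{\bf Introduction}. A real selfadjoint Schr\"odinger operator on a metric
graph is specified by a Lagrangian plane at every vertex. Novikov \cite{N}
developed scattering theory for finite graphs with tails in this language.
He showed that the Wronskian obeys the Kirchhoff law, and deduced that the
scattering matrix is symmetric and unitary. In his setting the tails supply
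the continuous spectrum, and a generic perturbation removes the eigenvalues
embedded in it.

What remains of this picture on an infinite graph whose Lagrangian planes
are all chosen at random? There are no free tails now, and the question
becomes the problem of extended states in a disordered medium. For a long
time such states were known essentially only on trees and tree strips
\cite{K,ASW,AW,KS,HJ}. Very recently they were obtained for the Anderson
model on the hyperbolic square lattice \cite{BO} and on $\mathbb Z^d$,
$d\ge3$ \cite{O1}. Each of these proofs uses the structure of the whole
graph. For general graphs the results known to us concern localization
\cite{JSW}. The difficulty is that waves do not obey Rayleigh's
monotonicity law. Adding wires cannot lower an electrical conductance,
but it can lower a transmission probability by interference.

We prove a substitute for that law. {\bf If a graph of bounded degree
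carries a binary tree, the planes at the vertices of this tree are random,
and the wave function has a large fixed number of components, then there
is absolutely continuous spectrum. This is true whatever the rest of the
graph is, and whatever real conditions are imposed there. If all planes
are random, the spectrum is purely absolutely continuous in the chosen
energy interval.} No symmetry, hyperbolicity or condition on cycles is
required. The theorem covers every nonamenable graph of bounded degree,
and also many amenable ones, including the Cayley graphs of all solvable
groups of exponential growth.

We close the vertices one at a time by the composition rule for scattering
matrices \cite{KoS}. Squared scattering amplitudes serve as conductances.
This use of them, and the idea of following the inverse of their Laplacian
while the disorder is revealed, occur in \cite{O1,O2}; there is a classical
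relative in \cite{KyS}. The final step is spectral averaging, as in
\cite{SW}. The new ingredient is a nonlinear, matrix-valued electrical
energy which decreases on average in an arbitrary environment.

\vspace{1cm}
\centerline{\Large Schr\"odinger Operators with Random Vertices}
\vspace{0.2cm}
\centerline{\Large Trees and Scattering Matrices}
\vspace{0.3cm}

Fix a number $k$. Let $\Gamma$ be a connected graph without loops or
multiple edges, with degrees $m_P\le k$. Its edges are unit intervals.
We consider
$$L\psi=-\psi''+u(x)\psi,\qquad \psi(x)\in\mathbb C^N,$$
with a real scalar potential, $|u|\le k$. At a vertex $P$ the values of
$\psi$, and its derivatives directed away from $P$, form two vectors of
dimension $M_P=Nm_P$. Put
$$\alpha_P=\psi(P)+i\psi'(P),\qquad \beta_P=\psi(P)-i\psi'(P).$$
The conditions given by real Lagrangian planes are exactly
\begin{equation}\label{vc}
\beta_P=U_P\alpha_P,\qquad U_P\ \hbox{unitary},\quad U_P^T=U_P .
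\end{equation}

\begin{deff}
A vertex is {\bf random} if its plane has the invariant distribution on
the Lagrangian Grassmannian, independently of the other vertices. Thus
$U_P=V^TV$ with $V$ Haar unitary (the circular orthogonal ensemble, COE).
\end{deff}

\begin{deff}
Take the infinite rooted binary tree and replace each edge by a path of
length at most $k$. We say that a graph {\bf carries a tree} if there is a
map of such a subdivided tree into it which takes edges to edges and is at
most $k$-to-one on vertices.
\end{deff}

A graph of bounded degree has this property for some $k$ whenever it
admits an injective Lipschitz map from the binary tree: join the images of
neighbors by shortest paths.

\begin{theo}\label{main}
For every $k$ and every bounded open interval $J\subset\mathbb R$ there is
$N_0$ with the following property. Let $N\ge N_0$, and let the random
vertices span a connected subgraph $\Gamma'\subset\Gamma$ which carries a
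tree. Fix arbitrary conditions (\ref{vc}) at the other vertices. Then
almost surely:

1. The absolutely continuous spectrum of $L$ contains $J$.

2. Every $L^2$ function supported on $\Gamma'$ has an absolutely
continuous spectral measure on $J$.

In particular, if all vertices are random, then $L$ has no eigenvalues and
no singular continuous spectrum in $J$.
\end{theo}

\begin{exa}
Every graph of bounded degree with positive Cheeger constant carries a tree
\cite{BS}. So does every graph of bounded degree containing such a subgraph.
\end{exa}

\begin{exa}
A Cayley graph carries a tree if the group contains a free semigroup on two
generators. By \cite{C} and the Tits alternative, this includes every
finitely generated elementary amenable or linear group which is not
virtually nilpotent. One of them is the lamplighter group. It has a Cayley
graph whose adjacency operator has pure point spectrum \cite{GZ}. On the
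same graph, random vertices give purely absolutely continuous spectrum
in $J$.
\end{exa}

We now introduce the scattering matrices. For a solution of $L\psi=z\psi$
on an edge, Green's formula reads
\begin{equation}\label{green}
\|\beta\|^2-\|\alpha\|^2=4\,{\rm Im}\,z\ \|\psi\|^2 .
\end{equation}
Hence for ${\rm Im}\,z\ge0$ the vector $\beta$ determines the solution,
and $\alpha=S(z)\beta$. On each edge $S(z)$ is a $2\times2$ contraction
tensored with the identity of $\mathbb C^N$. It is symmetric because the
Wronskian is constant. Its off-diagonal entry $t$ satisfies
\begin{equation}\label{t}
|t|^2\ge\tau(k,J)>0,\qquad z\in J+i[0,1].
\end{equation}
Indeed, the solution with $\beta=1$ at one end and $\beta=0$ at the other
has Cauchy data of size $|t|$ at the second end.

Let ${\rm Im}\,z>0$. Solutions satisfy $\|\beta\|\le C(z,k)\|\psi\|$, so
the direct sum over all edges has $\|S(z)\|<1$. Therefore $1-US(z)$ is
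invertible, where $U=\oplus U_P$. We can solve $(L-z)\psi=f$ on every edge
with $\beta=0$, and then add a homogeneous solution to satisfy (\ref{vc}).
Since $L$ is symmetric and real, it is selfadjoint on the functions in
$\oplus H^2$ satisfying (\ref{vc}).

\begin{deff}
Impose (\ref{vc}) at some of the vertices, called {\bf closed}. At the
remaining {\bf open} vertices prescribe $\beta$ and observe $\alpha$, as
one does at the tails. The resulting map is the {\bf reduced scattering
matrix}.
\end{deff}

We denote it by $S$ again, and its blocks by $S_{yy'}$. For
${\rm Im}\,z>0$ it is symmetric and $\|S\|<1$. An edge with two open ends
keeps its own matrix as a direct summand. If we close one more vertex $v$,
and $r$ denotes the other open vertices, then
\begin{equation}\label{close}
S'=S_{rr}+S_{rv}WS_{vr},\qquad W=(U_v^*-B)^{-1},\qquad B=S_{vv}.
\end{equation}
A wave arriving at the open vertices is transformed by
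$T=(1\ \ S_{rv}W)$. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for
the operator, Hilbert--Schmidt and trace norms.

\begin{lemm}\label{gap}
The vertices in the image of the tree can be listed as $v_1,v_2,\ldots$ so
that the following holds for some $\gamma=\gamma(k,J)>0$. If
$z\in J+i(0,1]$ and all vertices of $V_n=\{v_n,v_{n+1},\ldots\}$ are open,
then
\begin{equation}\label{G}
\sum_{y,y'}\|S_{yy'}\|_2^2f_yf_{y'}\le(1-\gamma)\sum_yM_yf_y^2
\end{equation}
for every real $f$ with finite support in $V_n$.
\end{lemm}

Proof. List the subdivided tree generation by generation, and order the
image vertices by their last preimages. Let $\mathcal T_n$ be the part of
the list which begins with the last preimage of $v_n$. It maps onto $V_n$
and contains the children of each of its vertices.

Let $A\subset\mathcal T_n$ be finite, and let $l$ edges lead from $A$ to
children outside $A$. Then $A$ has at most $l$ branching vertices. It
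splits into chains of at most $k$ vertices, each ending at a branching
vertex or at one of these $l$ edges. So $|A|\le2kl$. Apply Cheeger's
inequality to the pullback of $f$. Each edge of $\Gamma$ has at most $3k$
preimages, so
$$\sum_{\hbox{\scriptsize edges }yy'\hbox{\scriptsize\ in }V_n}
(f_y-f_{y'})^2\ge\gamma_0(k)\sum_yf_y^2 .$$
The numbers $\|S_{yy'}\|_2^2$ are symmetric and have row sums at most
$M_y$. On these edges they are at least $N\tau$, by (\ref{t}). This gives
(\ref{G}) with $\gamma=\tau\gamma_0/k$. The lemma is proved.

\vspace{1cm}
\centerline{\Large Spreading of Waves}
\centerline{and}
\centerline{\Large a Nonlinear Energy}
\vspace{0.3cm}

This section concerns finite matrices only. Fix $0<\gamma\le1/2$. Take
vertices $1,\ldots,m$ with dimensions $M_y\in[\gamma M,M]$ and a symmetric
matrix $S$ with $\|S\|<1$. Close the vertices in this order by
(\ref{close}), with independent COE matrices. Assume that (\ref{G}) holds
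on the remaining vertices at every stage. Let a matrix $\sigma\ge0$ evolve
by $\sigma\mapsto T\sigma T^*$. A single subscript denotes a diagonal
block. Let $\pi_v$ be the value of $\Tr\sigma_v$ just before $v$ is closed.

\begin{theo}\label{spread}
If $M\ge M_0(\gamma)$, then in terms of the initial $\sigma$
$$\E\sum_v\pi_v^2\le C(\gamma)\sum_y(\Tr\sigma_y)^2 .$$
\end{theo}

The proof occupies the rest of the section. Constants $C$ depend only on
$\gamma$. We choose first a small $\mu\le\gamma/2$, then a large $A$, and
finally a large $M$. The symbols $O_A$ and $o(\cdot)$ refer to
$M\to\infty$. They may depend on $\gamma,\mu,A$, and are uniform in all
other data. The properties of $W$ which we need are Lemmas \ref{W1} and
\ref{W2} of the Appendix.

{\bf The energy.} Put $\la F,G\ra=\Tr FG$ and $\cS F=SF^TS^*$. The map
$\cS$ preserves positivity and does not increase $\|\cdot\|_2$. Since
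$S^T=S$, the form $\la F,\cS G\ra$ is symmetric. For a matrix $\Theta\ge0$
of size $M_y$ define $\hat\Theta=\Theta/\|\Theta\|_2$ (with $\hat0=0$) and
\begin{gather*}
\nu(\Theta)=\Tr\Theta+A\|\Theta\|_2,\qquad
g(\Theta)=\frac{\nu(\Theta)}{(1-\mu)M_y},\\
\Phi(\Theta)=g(\Theta)(1+A\hat\Theta),\qquad
\cP(\Theta)=g(\Theta)\nu(\Theta).
\end{gather*}
We have $\la\Phi(\Theta),\Theta'\ra\le g(\Theta)\nu(\Theta')$, with
equality for $\Theta'=\Theta$. Also
\begin{equation}\label{el}
|g(\Theta')-g(\Theta)|\le\frac{C}{\sqrt M}\|\Theta'-\Theta\|_2,\qquad
\|\hat\Theta'-\hat\Theta\|_2\le2\frac{\|\Theta'-\Theta\|_2}{\|\Theta\|_2}.
\end{equation}
For a matrix on the whole space, $\Phi$ acts on its diagonal blocks and
returns a block diagonal matrix.

\begin{lemm}\label{energy}
The equation $F=\Phi(\sigma+\cS F)$ has a unique solution $F\ge0$. Its
{\bf energy} $I=\la F,\sigma\ra$ satisfies
\begin{equation}\label{I0}
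0\le I\le CA^2M^{-1}\sum_y(\Tr\sigma_y)^2 .
\end{equation}
For every block diagonal $G\ge0$, with $\Theta=\sigma+\cS G$, we have
\begin{equation}\label{var}
I\le\sum_y\cP(\Theta_y)-\la G,\cS G\ra+C\|\Phi(\Theta)-G\|_2^2,
\end{equation}
with equality for $G=F$.
\end{lemm}

For $A=\mu=0$ the equation would be Kirchhoff's, with conductances
$\|S_{yy'}\|_2^2$ and sources $\Tr\sigma_y$. The term with $A$ charges
extra for waves concentrated in a few channels. Their interference is not
small even when $M$ is large.

Proof. Let $\Pi$ be the orthogonal projection onto block diagonal matrices
with scalar blocks. By (\ref{el}), the map $\Phi-(1-\mu)^{-1}\Pi$ has
Lipschitz constant $O_A(M^{-1/2})$. By (\ref{G}), $\Pi\cS\Pi$ has norm at
most $1-\gamma$. So $\mathcal D=(1-\mu)^{-1}\Pi\cS$ satisfies
$\sum_{j\ge0}\|\mathcal D^j\|\le3/\gamma$. In the norm
$\sum_j\|\mathcal D^jF\|_2$ it is a contraction with ratio $1-\gamma/3$.
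For large $M$ the nonlinear map is therefore a contraction of the positive
cone, with ratio $1-\gamma/4$. This gives $F$ and the bound
\begin{equation}\label{res}
\|F-G\|_2\le C\|\Phi(\sigma+\cS G)-G\|_2 .
\end{equation}
For $G=0$ we get $\|F\|_2^2\le CA^2M^{-1}\sum(\Tr\sigma_y)^2$. Together
with $\|F_y\|\le(1+A)M_y^{-1/2}\|F_y\|_2$, this proves (\ref{I0}).

Next put $\Theta^F=\sigma+\cS F$. Expanding, we find
$$I=2\la F,\Theta\ra-\la F,\Theta^F\ra-\la G,\cS G\ra
+\la F-G,\cS(F-G)\ra .$$
Block $y$ contributes at most
$g(\Theta^F_y)(2\nu(\Theta_y)-\nu(\Theta_y^F))\le\cP(\Theta_y)$ to the
first two terms. The last term is bounded by (\ref{res}). The lemma is
proved.

\begin{lemm}\label{step}
Let $v$ be the next vertex to be closed. There are numbers $e_y\ge0$,
independent of $U_v$, such that the energy $I'$ of $S'$ and
$\sigma'=T\sigma T^*+\oplus_ye_y1$ satisfies
$$\E I'\le I-(\Tr\sigma_v)^2/M .$$
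\end{lemm}

Theorem \ref{spread} follows by summing this inequality and using
(\ref{I0}). The added sources do no harm, since
$\sigma\mapsto T\sigma T^*$ preserves order and they can only increase
$\pi_v$.

Proof of Lemma \ref{step}. {\bf 1. Notation.} From now on $y\ne v$. Let
$F^\circ$ be $F$ with the block $F_v$ replaced by zero. Put
$$\Theta=\sigma+\cS F,\qquad
\Theta^\circ=\sigma+\cS F^\circ=\Psi\Psi^*,\qquad g_y=g(\Theta_y),
\quad g_v=g(\Theta_v).$$
Here $\Psi$ is any square root, with block rows $\Psi_y,\Psi_v$. At $v$ put
\begin{gather*}
D=(\cS F^\circ)_v,\qquad \Omega=\Theta^\circ_v=\sigma_v+D,\\
a=\Tr\Omega,\qquad b=\|\Omega\|_2,\qquad d=M_v-\|B\|_2^2 .
\end{gather*}
By (\ref{G}), $d\ge\gamma M_v$. For each $y$ put
$$X=S_{yv},\qquad Q_y=XX^*,\qquad q_y=X^*X,\qquad c_y=\Tr Q_y .$$
Since $S$ is a contraction, $\sum c_y\le d$ and
$\|Q_y\|_2\le\min(c_y,\sqrt{c_y})$. We have
\begin{equation}\label{blocks}
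\Theta_y=\Theta_y^\circ+XF_v^TX^*\ge g_vQ_y,\qquad
\Theta_v=\Omega+BF_v^TB^*,\qquad D^T=\sum_yX^*F_yX .
\end{equation}
If $g_v=0$, then $\Omega=0$, the new solution is $F^\circ$, and $I'=I$. So
assume $g_v>0$. Blocks with $c_y=0$ do not change; we take $e_y=0$ there
and omit them from the sums.

Substitute the middle formula of (\ref{blocks}) into the definition of
$g_v$. The term $BF_v^TB^*$ has trace $(M_v-d)g_v+O_A(\sqrt M)g_v$ and
Hilbert--Schmidt norm $O_A(\sqrt M)g_v$. Hence
\begin{equation}\label{eta}
\eta:=dg_v-a-Ab=(\mu+o(1))M_vg_v>0 .
\end{equation}
In particular $b\le a\le dg_v$. Taking the trace of $D$ gives
\begin{equation}\label{h}
\sum_yg_yc_y\le a-Ah\le Mg_v,\qquad
h:=\sum_yg_y\la\hat\Theta_y,Q_y\ra\ge\frac AM\sum_y\la\Theta_y,Q_y\ra .
\end{equation}

We shall use $G=F^\circ$ in (\ref{var}) for the new system. The blocks of
$\Theta'=\sigma'+\cS'F^\circ$ are
$$\Theta'_y=\Xi\Xi^*+e_y1,\qquad \Xi=\Psi_y+XW\Psi_v .$$

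{\bf 2. The mean of $\nu$.} Put $Y=\Psi_v\Psi_y^*$ and
$b^\circ=\|\Theta_y^\circ\|_2$. Then $\|Y\|_2^2\le bb^\circ$,
$YY^*\le b^\circ\Omega$, and
$$\Xi\Xi^*=\Theta^\circ_y+K_1+K_2,\qquad K_1=XWY+(XWY)^*,\qquad
K_2=XW\Omega W^*X^* .$$
First replace $W$ by the Gaussian matrix $Z$ of Lemma \ref{W2}, for which
$\E Z\Omega Z^*=(a+\Omega^T)/d$. Put
$\kappa_y=(c_yb+\la q_y,\Omega^T\ra)/d$. Wick's rule gives
\begin{gather*}
\bar K:=\E K_2=X(a+\Omega^T)X^*/d,\qquad
\E\|K_1\|_2^2\le2b^\circ\kappa_y,\\
\E\|K_2-\bar K\|_2^2=d^{-2}\|\Omega^{1/2}(c_y+q_y^T)\Omega^{1/2}\|_2^2
\le\kappa_y^2 .
\end{gather*}
Odd moments vanish. So in the Gaussian case
$$\E\|\Xi\Xi^*\|_2^2\le(\|\Theta_y^\circ+\bar K\|_2+\kappa_y)^2 .$$

Now return to $W$. In $\Tr\Xi\Xi^*$ and $\|\Xi\Xi^*\|_2^2$, the terms
containing only $W$, or only $W^*$, have mean zero. Up to conjugation, the
other random terms are the traces of
\begin{gather*}
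q_yW\Omega W^*,\qquad X^*\Theta_y^\circ XW\Omega W^*,\qquad q_yWYY^*W^*,\\
q_yW(YX)W\Omega W^*,\qquad (q_yW\Omega W^*)^2 .
\end{gather*}
Decompose the fixed factors into matrices of rank one. By Lemma \ref{W2},
the mean of a term of degree $j$ differs from its Gaussian value by
$o(M^{-j/2})$ times the product of their trace norms. Put
$\ell=c_ya/M\le c_yg_v$, and note that $\|YX\|_1^2\le M\ell b^\circ$. The
error is $o(1)\ell$ for the first term and $o(1)(\ell b^\circ+\ell^2)$ for
the others. Consequently, for some $\varepsilon=o(1)$,
$$\E\nu(\Xi\Xi^*)\le\nu(\Theta_y^\circ+\bar K)+A\kappa_y
+\varepsilon c_yg_v .$$
Put $H=F_v-(a+\Omega)/d$ and $H_y=XH^TX^*$, so that
$\Theta_y^\circ+\bar K=\Theta_y-H_y$. Concavity of the square root gives
$\E\nu(\Xi\Xi^*)\le\nu(\Theta_y)+s_y$, where
\begin{equation}\label{s}
s_y=-\la1+A\hat\Theta_y,H_y\ra+A\kappa_y
+\frac{A\|H_y\|_2^2}{2\|\Theta_y\|_2}+\varepsilon c_yg_v .
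\end{equation}
By continuity we can {\bf choose $e_y\ge0$ so that
$\E\nu(\Theta'_y)=\nu(\Theta_y)+s_y$ exactly}.

The matrix $H$ differs from the scalar $g_v-a/d$ by $O_A(g_v)$ in
$\|\cdot\|_2$. Thus $\|H_y\|_2=O_A(g_v\|Q_y\|_2)$. Using (\ref{blocks}) for
the third term of (\ref{s}), we get
\begin{equation}\label{ssize}
s_y=-c_y\eta/d+O_A(g_v\|Q_y\|_2)+\varepsilon c_yg_v,\qquad
\sum_ys_y^2\le(3\mu^2+o(1))M^2g_v^2 .
\end{equation}
By Jensen's inequality $\E\nu(\Xi\Xi^*)\ge\nu(\Theta_y^\circ)$. Therefore
\begin{equation}\label{e}
e_yM_y\le\nu(XF_v^TX^*)+s_y=O_A(c_yg_v).
\end{equation}

{\bf 3. Fluctuations.} The gradient of $\nu(\Theta'_y)$ with respect to
$W$ has squared norm at most
$$4\|\Psi_v\Xi^*(1+A\hat\Theta'_y)X\|_2^2
\le4(1+A)^2\,b\,\la Q_y,\Theta'_y\ra .$$
Here we used $\Xi\Xi^*\le\Theta'_y$ and the fact that $\hat\Theta'_y$
commutes with $\Theta'_y$. We have
$\Theta'_y\le2\Theta_y^\circ+2K_2+e_y1$. Lemma \ref{W1}, applied to rank
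one pieces, gives
$$\E\,\|W\|^4\la Q_y,K_2\ra\le C\|Q_y\|_2^2\,a/M\le C\la Q_y,\Theta_y\ra .$$
The Poincar\'e inequality of the same lemma now yields
$${\rm Var}\,\nu(\Theta'_y)\le
CA^2bM^{-1}(\la Q_y,\Theta_y\ra+e_yc_y).$$
Combining this with (\ref{h}), (\ref{ssize}) and (\ref{e}), we obtain
\begin{equation}\label{fl}
\frac1M\sum_y\E\,(\nu(\Theta'_y)-\nu(\Theta_y))^2\le
\mathcal E:=\frac{CAbh}M+(C\mu^2+o(1))Mg_v^2 .
\end{equation}

The change of $\hat\Theta_y$ is negligible. To see this, write
$\Theta'_y-\Theta_y=K_1+K_3$. Then
$\E\|K_1\|_2^2\le Cc_yg_v\|\Theta_y\|_2$. The matrix
$K_3=K_2+e_y1-XF_v^TX^*$ satisfies $\E\|K_3\|_2=O_A(c_yg_v)$, as we see by
taking the traces of its three terms. Since
$\|\hat\Theta'_y-\hat\Theta_y\|_2\le2$, formula (\ref{el}) implies
$$\E\|\hat\Theta'_y-\hat\Theta_y\|_2^2\le
8\frac{\E\|K_1\|_2^2}{\|\Theta_y\|_2^2}+8\frac{\E\|K_3\|_2}{\|\Theta_y\|_2}
=O_A\Big(\frac{c_yg_v}{\|\Theta_y\|_2}\Big).$$
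Multiply by $A^2g_y^2$ and sum over $y$. We have
$g_y\le CM^{-1/2}\|\Theta_y\|_2$, so by (\ref{h}) the sum is
$O_A(\sqrt M)g_v^2$. Increasing the constants in $\mathcal E$, we conclude
that
\begin{equation}\label{fl2}
\E\|\Phi(\Theta')-F^\circ\|_2^2\le\mathcal E .
\end{equation}

{\bf 4. The balance.} Use the case of equality in (\ref{var}), together
with $\cP(\Theta_v)=\la F_v,\Theta_v\ra$. This gives
$$I=\sum_y\cP(\Theta_y)-\la F^\circ,\cS F^\circ\ra
-\la F_v,D-\sigma_v\ra .$$
By (\ref{close}) and Lemma \ref{W2},
$$\E\la F^\circ,\cS'F^\circ\ra-\la F^\circ,\cS F^\circ\ra
=\E\Tr D^TWDW^*\ge(\Tr D)^2/d-o(M)g_v^2 .$$
Apply (\ref{var}) to $I'$, expand the squares $\cP(\Theta'_y)$, and use
(\ref{fl}) and (\ref{fl2}). With larger constants in $\mathcal E$,
\begin{equation}\label{bal}
\E I'-I\le2\sum_yg_ys_y+\la F_v,D-\sigma_v\ra-(\Tr D)^2/d+\mathcal E .
\end{equation}

The last two terms of (\ref{s}) contribute $o(M)g_v^2$ to $\sum g_ys_y$.
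For the other terms use (\ref{blocks}), (\ref{h}) and
$\sum g_yq_y^T\le D\le\Omega$:
$$\sum_yg_ys_y\le-\la H,D\ra+\frac Ad\big(b(a-Ah)+b^2\big)+o(M)g_v^2 .$$
Since $F_v=H+(a+\Omega)/d$ and $\Omega=D+\sigma_v$,
$$\la F_v,D-\sigma_v\ra-\frac{(\Tr D)^2}d\le
\la H,D-\sigma_v\ra+\frac{b^2-(\Tr\sigma_v)^2}d .$$
The terms with $H$ in (\ref{bal}) add up to $-\la H,\Omega\ra$. By
(\ref{blocks}), $\la\hat\Theta_v,\Omega\ra\ge b-\|F_v\|_2$. So
(\ref{eta}) gives
\begin{align*}
\la H,\Omega\ra&\ge g_v(a+Ab)-\frac{a^2+b^2}d-o(M)g_v^2\\
&=\frac{2Aab+(A^2-1)b^2+\eta(a+Ab)}d-o(M)g_v^2 .
\end{align*}
The terms $2Aab/d$ cancel, and we are left with
$$\E I'-I\le-\frac{(\Tr\sigma_v)^2+\eta(a+Ab)+2A^2bh+(A^2-2A-2)b^2}{d}
+\mathcal E .$$
By (\ref{eta}) and $\mu\le\gamma/2$ we have
$\eta(a+Ab)/d=\eta(g_v-\eta/d)\ge\mu M_vg_v^2/3$. For small $\mu$ and
large $M$ this exceeds the second term of $\mathcal E$. For large $A$ the
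quantity $2A^2bh/d$ is at least the first term of $\mathcal E$, and
$A^2-2A-2>0$. Finally $d\le M$. Lemma \ref{step} and Theorem \ref{spread}
are proved.

\vspace{1cm}
\centerline{\Large Escape to Infinity and the Spectrum}
\vspace{0.3cm}

We now prove Theorem \ref{main}. Take $M=kN$, and decrease $\gamma$ so
that $\gamma\le\min(1/k,1/2)$. Fix a random vertex $P$. Let $R(z)$ be the
reduced scattering matrix when only $P$ is open. For $n$ so large that
$P\notin V_n$, let $R_n(z)$ be the block $S_{PP}$ when exactly $P$ and
$V_n$ are open. Put
$$\delta=\Tr(1-R^*R),\qquad \delta_n=\Tr(1-R_n^*R_n).$$
These numbers measure the current which does not return to $P$. Let
$\mathcal F_n$ be generated by the matrices $U$ outside $V_n$.

\begin{lemm}\label{escape}
For $N\ge N_0$ and almost every $\lambda\in J$, we have
$\delta(\lambda+i0)>0$ almost surely.
\end{lemm}

Proof. Let $z\in J+i(0,1]$. The increments of $R_n$ are $S_{Pv}WS_{vP}$, so
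$R_n$ is a bounded martingale. It converges to $R$, because each term of
the Neumann series involves finitely many vertices. Thus
$R_n=\E(R|\mathcal F_n)$.

Condition on $\mathcal F_n$. Apply Theorem \ref{spread} to
$v_n,\ldots,v_m$ with $\sigma=S_{\cdot P}S_{\cdot P}^*$, and let
$m\to\infty$. Its hypothesis holds by Lemma \ref{gap}. Since
$\Tr\sigma\le\delta_n$, we get $\E\sum\pi_v^2\le C\delta_n^2$. Here $\pi_v$
equals $\|S_{vP}\|_2^2$ at the moment of closing. By Lemma \ref{W1}, both
$\|S_{Pv}WS_{vP}\|_2^2$ and $|\Tr R_n^*S_{Pv}WS_{vP}|^2$ have mean at most
$C\pi_v^2/M$ over $U_v$. The increments are orthogonal, and
$$\delta_n-\delta=2\,{\rm Re}\Tr R_n^*(R-R_n)+\|R-R_n\|_2^2 .$$
It follows that
\begin{equation}\label{conc}
\E\big(|\delta-\delta_n|\,\big|\,\mathcal F_n\big)\le
CM^{-1/2}\delta_n(1+\delta_n).
\end{equation}
All blocks of reduced matrices are bounded and holomorphic in $z$. By
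Fubini's theorem, for almost every $\lambda$ the countably many blocks used
here have boundary values almost surely. Fix such a $\lambda$. The
martingale property and (\ref{conc}) pass to $z=\lambda+i0$ by bounded
convergence.

We claim that $\delta_n>0$ almost surely. Choose a simple path
$P=P_0,\ldots,P_l$ in $\Gamma'$ with only $P_l$ in $V_n$. Start with this
path and $V_n$ open, and close $P_1,\ldots,P_{l-1}$ in order. Formula
(\ref{close}) remains valid almost surely on the boundary: the COE is
invariant under multiplication by a phase $\zeta$, and $\det(1-\zeta BU)$
is a nonzero polynomial. Initially $S_{P_1P}\ne0$, by (\ref{t}). Suppose
$S_{P_jP}\ne0$ and close $P_j$. The wave which reaches $P_{j+1}$ along the
edge $P_jP_{j+1}$ is $t$ times the rows of $WS_{P_jP}$ belonging to this
edge. As a function of $\zeta$ it is rational. Its linear term contains the
corresponding rows of $U_{P_j}S_{P_jP}$, which are almost surely nonzero.
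By induction $S_{P_lP}\ne0$, and the claim follows.

For large $N$, inequality (\ref{conc}) therefore gives
$\mathbf P(\delta=0|\mathcal F_n)\le1/2$ whenever $\delta_n\le1$. On the
event $\delta=0$, martingale convergence gives both $\delta_n\to0$ and
$\mathbf P(\delta=0|\mathcal F_n)\to1$. So this event has probability zero.
The lemma is proved.

At these energies {\bf the spectral radius of $U_PR(\lambda+i0)$ is almost
surely less than one}. Indeed, $U_P$ is independent of $R$. By Takagi's
factorization and the invariance of the COE we may take
$R={\rm diag}(r_j)$, with $0\le r_j\le1$ and $r_1<1$. An eigenvector of
$U_PR$ with eigenvalue of modulus one would be an eigenvector of $U_P$ with
zero first coordinate. This has probability zero, since a COE matrix has
simple spectrum and a Haar orthogonal matrix of eigenvectors.

For $\xi\in\mathbb C^{M_P}$ let $\psi_z$ be the $L^2$ solution of the
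equation on the edges with $\beta-U\alpha=\xi$. Then
$\beta_P=(1-U_PR)^{-1}\xi$. The difference $\psi_z-\psi_i$ satisfies
(\ref{vc}), so $\psi_z=(L-i)(L-z)^{-1}\psi_i$. By (\ref{green}),
$$\rho(z):=4\,{\rm Im}\,z\,\|\psi_z\|^2
=2\,{\rm Re}\,(\xi^*\beta_P)-\|\xi\|^2=\|\beta_P\|^2-\|R\beta_P\|^2 .$$
Thus $\rho$ is the Poisson integral of a measure $m_\xi$, equal to
$4\pi(1+\lambda^2)$ times the spectral measure of $\psi_i$.

Replace $U_P$ by $\zeta U_P$ and average over $|\zeta|=1$. The geometric
series for $\beta_P$ shows that $\E\rho(z)=\|\xi\|^2$. Hence
$\E m_\xi=\|\xi\|^2d\lambda$. For almost every $\lambda\in J$ the same
series converges on the boundary, so $\E\rho(\lambda+i0)=\|\xi\|^2$ as
well. But $\rho(\lambda+i0)$ is the density of the absolutely continuous
part of $m_\xi$. Therefore the singular part of $m_\xi$ vanishes on $J$
almost surely. Since $R(\lambda+i0)$ is not unitary, the sum of these
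densities over a basis of vectors $\xi$ is positive almost everywhere in
$J$. This proves statement 1.

Consider an edge of $\Gamma'$. Any solution on it, extended by zero, is a
sum of two functions $\psi_z$ attached to its ends. As $z$ varies, these
solutions span a dense subspace of $L^2$ on the edge. This proves statement
2, and Theorem \ref{main} is proved.

\begin{rema}
The number $N_0$ depends on $J$, and we make no claim about the scalar
Anderson model. The geometry enters only through (\ref{G}). We need this
gap in order to take $\mu>0$, which absorbs the errors of size $o(M)g_v^2$.
For this reason the proof does not reach graphs of subexponential growth.
\end{rema}

{\bf Conjecture}: With all vertices random and $N$ large, the conclusion of
Theorem \ref{main} holds on every Cayley graph with transient random walk.

\vspace{1cm}
\centerline{\Large Appendix: Two Lemmas}
\vspace{0.2cm}
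\centerline{\Large 1. Absence of Resonance. 2. Gaussian Moments}
\vspace{0.3cm}

Let $B$ be a symmetric matrix of size $M$ with $\|B\|<1$ and
$d=M-\|B\|_2^2\ge\gamma M$. Let $U$ be a COE matrix and $W=(U^*-B)^{-1}$.
An {\bf entry} of $W$ means a number $x^TWy$ with fixed unit vectors $x,y$.
The matrix $W=U+UBU+\ldots$ has no constant term. Averaging over the phase
of $U$ shows that every nonempty product of entries has mean zero.

\begin{lemm}\label{W1}
For $p\ge2$ and $M\ge M_0(\gamma,p)$ we have $\E\|W\|^p\le C(\gamma,p)$.
Every locally Lipschitz function $f(W)$ satisfies
$$\E|f-\E f|^p\le C(p)M^{-p/2}\,\E\big(\|W\|^2\|\nabla f\|_2\big)^p .$$
In particular, the entries are $O(M^{-1/2})$ in $L^p$, uniformly in $B$.
\end{lemm}

Proof. We may assume $B={\rm diag}(r_j)$ with $r_j\ge0$. Let $n$ be the
number of indices with $1-r_j^2\ge\gamma/2$. Then $n\ge\gamma M/2$.

Suppose $\|W\|\ge\epsilon^{-2}$, where $\epsilon\le1$. There is a unit
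vector $x$ with $\|U^*x-Bx\|\le\epsilon^2$. Then
$\sum(1-r_j^2)|x_j|^2\le2\epsilon^2$, and hence $\|Ux-x\|\le3\epsilon$.
Since $\bar U=U^*$, the same holds for $\bar x$. Normalize the larger of
${\rm Re}\,x$ and ${\rm Im}\,x$. We obtain a real unit vector $y$ with
$\|Uy-y\|\le5\epsilon$, lying within $C\epsilon$ of a fixed real subspace
of dimension $M-n$.

The unit sphere of that subspace has an $\epsilon$-net of size at most
$(3/\epsilon)^{M-n}$. For a fixed real unit $y$ and $U=V^TV$ we have
$\|Uy-y\|=2\|{\rm Im}\,Vy\|$, and $Vy$ is uniform on the sphere of
$\mathbb C^M$. So $\|Uy-y\|\le C\epsilon$ has probability at most
$(C\epsilon)^M$. Therefore
$$\mathbf P(\|W\|\ge\epsilon^{-2})\le C^M\epsilon^{\gamma M/2},$$
which gives the moment bound.

The unitary group satisfies a logarithmic Sobolev inequality, and hence a
Poincar\'e inequality, with constant $C/M$ in the Hilbert--Schmidt metric
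\cite{MM}. Applying it to powers of a function gives its usual $L^p$ form.
It remains to note that $\|dW\|_2\le2\|W\|^2\|dV\|_2$. The lemma is proved.

\begin{lemm}\label{W2}
Let $Z$ be the centered symmetric complex Gaussian matrix with
$$\E Z_{ij}Z_{kl}=0,\qquad
\E Z_{ij}\bar Z_{kl}=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/d .$$
The mean of a product of $j\le4$ entries of $W$ and their conjugates
differs from the same mean for $Z$ by $o(M^{-j/2})$. This is uniform in $B$
and in the vectors.
\end{lemm}

Proof. The vectors lie in a subspace $E$ of dimension 8. Let $V$ be Haar
unitary and independent of $U$. Choose a unitary $V_1$ which agrees with
$V$ on $E$ and is the identity on $(E+VE)^\perp$. Then
$$V_1^TWV_1=(U_1^*-B_1)^{-1},\qquad U_1=V_1^TUV_1,\qquad
B_1=V_1^*B\bar V_1 .$$
Given $V$, the matrix $U_1$ is COE. The matrix $B_1$ has the same singular
values as $B$, and $B_1-B$ has rank at most 32. By the resolvent identity
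and Lemma \ref{W1}, the entries of $(U_1^*-B_1)^{-1}$ and $(U_1^*-B)^{-1}$
differ by $O(M^{-1})$ in $L^4$. So we may replace $W$ by $V^TWV$.

The restriction of $V$ to $E$ has the law of $G(G^*G)^{-1/2}$, where $G$ is
a standard complex Gaussian $M\times8$ matrix. Here
$(G^*G/M)^{-1/2}=1+O(M^{-1/2})$ in every fixed $L^p$. So we may use
$M^{-1}G^TWG$ instead. Given $W$, Takagi's factorization shows that this
has the law of $M^{-1}\sum_iw_iG_i^TG_i$. The $w_i$ are the singular values
of $W$, and the $G_i$ are the rows of $G$. The summands are independent and
centered. The covariance is that of $Z$, with $1/d$ replaced by
$s=\|W\|_2^2/M^2$. The cumulants of order $j=3,4$ are $O(\|W\|^jM^{1-j})$.
By Lemma \ref{W1}, ${\rm Var}\,s=O(M^{-4})$. This proves the statement with
$\E s$ in place of $1/d$.

Finally, $U^*W=1+BW$ implies
$$W^*(1-B^*B)W=1+BW+W^*B^* .$$
Take the mean of the trace. The right side gives $M$. By what we have just
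proved, the left side gives $d(M+1)\E s+o(M)$. Hence $\E s=1/d+o(1/M)$, and
the lemma is proved.

\end{document}
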